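\documentclass{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\bd}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\ric}{\operatorname{Ric}}
\newcommand{\biric}{\operatorname{biRic}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\sing}{\operatorname{sing}}
\renewcommand{\div}{\operatorname{div}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

\begin{document}
\title{Positive bi-Ricci curvature and virtually free fundamental groups}
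\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed manifold of any dimension with positive bi-Ricci curvature has virtually free fundamental group, and that every finitely generated virtually free group arises in this way. This settles the case $m=2$ of a conjecture of Mazurowski, Wang and Yao on positive $m$-intermediate curvature, without the dimension bound assumed in the conjecture. We also prove the case $n=7$, $m=5$ for fundamental groups of subexponential dimension growth.
\end{abstract}

\maketitle

\section{Introduction}

A closed manifold with positive Ricci curvature has finite fundamental group, whereas positive scalar curvature does not restrict the fundamental group in dimensions four and higher. Brendle, Hirsch and Johne \cite{BHJ} introduced a scale of conditions between these two. A manifold $M^n$ has \emph{positive $m$-intermediate curvature} if
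\[
C_m(e_1,\dots,e_m)=\sum_{p=1}^m\sum_{q=p+1}^n\sec(e_p,e_q)>0
\]
for every orthonormal frame $e_1,\dots,e_n$. Here $C_1$ is the Ricci curvature, $2C_{n-1}$ is the scalar curvature, and $C_2$ is the \emph{bi-Ricci curvature} of Shen and Ye \cite{SY1},
\[
\biric(e_1,e_2)=\ric(e_1,e_1)+\ric(e_2,e_2)-\sec(e_1,e_2).
\]
Closed manifolds are assumed connected. Following \cite{MWY}, a closed manifold $M^n$ is \emph{$m$-acyclic} if its universal cover $\overline M$ satisfies $H_k(\overline M;\Z)=0$ for $n-m+1\le k\le n$.

\begin{conj}[Mazurowski--Wang--Yao \cite{MWY}]\label{conj}
A closed $m$-acyclic manifold of dimension $3\le n\le7$ has no metric of positive $m$-intermediate curvature.
\end{conj}

Mazurowski, Wang and Yao proved this for $n\le5$, and for $n=6$ with $m\le4$. The case $m=1$ follows from the Bonnet--Myers theorem. The case $m=n-1$ is the $K(\pi,1)$ conjecture, which is proved in all dimensions in a recent preprint of OpenAI \cite{OA1}. This leaves $n=7$ and $m\in\{2,3,4,5\}$.

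Our main result settles the case $m=2$ in all dimensions, with a stronger conclusion.

\begin{theorem}[Main Theorem]\label{main}
Let $M^n$, $n\ge3$, be a closed manifold with positive bi-Ricci curvature. Then $\overline M$ is quasi-isometric to a tree, and $\pi_1(M)$ is virtually free. In particular, $M$ is not $2$-acyclic.
\end{theorem}

Virtual freeness was known for $n\le5$; see Xu \cite{Xu} and Ma \cite{Ma}. Two families of examples due to Xu \cite{Xu} mark the limits of Theorem \ref{main}. First, for $n\ge6$ there are complete simply connected manifolds with $\biric\ge1$ and infinite Urysohn $1$-width, so the compact quotient cannot simply be dropped. Second, the $m$-acyclic manifold $S^{n-m}\times T^m$ has positive $m$-intermediate curvature when $n(m-2)>m^2-2$. Thus the conclusion of Conjecture \ref{conj} holds in all dimensions exactly when $m\le2$.

Our second result concerns $m=5$. Let $k(r)$ be the least number of families needed to cover $\overline M$, where each family consists of uniformly bounded sets at mutual distance greater than $r$. We say that $\pi_1(M)$ has \emph{subexponential dimension growth} if $\liminf_{r\to\infty}r^{-1}\log k(r)=0$; compare \cite{DS}. Groups of finite asymptotic dimension and groups of subexponential growth have this property.

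\begin{theorem}\label{seven}
Let $M^7$ be closed and $5$-acyclic, and suppose that $\pi_1(M)$ has subexponential dimension growth. Then $M$ has no metric of positive $5$-intermediate curvature.
\end{theorem}

The Main Theorem also extends the bi-Ricci cases of the mapping and classification theorems of \cite{MWY}, and it determines which fundamental groups occur.

\begin{theorem}\label{mapping}
Let $M'\to M$ be a map of non-zero degree between closed oriented $n$-manifolds, $n\ge3$. If $M'$ has positive bi-Ricci curvature, then $\pi_1(M)$ is virtually free. In particular, $M$ is not $2$-acyclic.
\end{theorem}

\begin{theorem}\label{classification}
\begin{enumerate}
\item A group is the fundamental group of some closed manifold with positive bi-Ricci curvature if and only if it is finitely generated and virtually free.
\item Suppose $M^n$, $n\ge5$, is closed with positive bi-Ricci curvature, and $\pi_i(M)=0$ for $2\le i\le n/2$. Then $M$ is finitely covered by a manifold homeomorphic to $S^n$ or to a connected sum of copies of $S^{n-1}\times S^1$.
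\end{enumerate}
\end{theorem}

\subsection{Further Discussion and Proof Ideas}

The earlier proofs for $m=2$ rest on diameter bounds of Shen--Ye type for stable minimal hypersurfaces or $\mu$-bubbles. Such a hypersurface has positive Ricci curvature in a spectral sense, with a positive supersolution of the Jacobi operator as weight. In high dimensions this does not force compactness: hyperbolic $6$-space satisfies $\lambda_1(-\Delta+\ric)>0$. Antonelli and Xu \cite{AX} showed that a diameter bound survives when the weight is bounded above and below. This is automatic on a closed hypersurface, and Zhu \cite{Zhu2} has recently proved a sharp systolic inequality in all dimensions for closed $M$ with $H_{n-1}(M;\Z)\neq0$. For a general fundamental group there is no closed hypersurface to start from.

We show that a lower bound on the weight is enough when the hypersurface is not collapsed (Lemma \ref{compact}). To produce such a weight, we take a steep Lipschitz function $F$ on $\overline M$ and solve
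\begin{equation}\label{pde}
\div\frac{DU}{W}=\tau(U-F)\Big(1+\frac{\Lambda}{W}\Big),\qquad W=\sqrt{1+|DU|^2},
\end{equation}
with $\Lambda$ large and $\tau$ very small. Near a point where $W$ is large and almost maximal, the graph resembles a vertical cylinder, and $1/W$ supplies the weight. The cylinder has mean curvature $\delta=\tau(U-F)$, so we need $\delta$ to be small. Barriers do not give this when $\pi_1(M)$ is non-amenable.

The main step is to deduce the smallness of $\delta$ from the curvature hypothesis. Where $\delta$ is not small, the graph is close to a translating soliton of mean curvature flow, and it carries a natural drift Laplacian. In the Bochner formula for this operator, the drift cancels most of the bad term in the Gauss equation. This gives a quantitative Liouville theorem in every dimension. On the other hand, the associated diffusion escapes at linear speed, and a weighted energy estimate shows that these two facts are incompatible. The model for this last step is the relation between speed, entropy and the Liouville property for random walks \cite{KV,Var}, although we use no probability.

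Equation \eqref{pde} combines the capillarity term of Schoen and Yau \cite{SchY} with the translator term of Ilmanen \cite{Ilm}. Smooth graphs of prescribed mean curvature are also central to \cite{OA1,OA2}, and the slope bound in Lemma \ref{basic} is obtained as in \cite{OA2}. The pairing of Bochner's formula with stability under a bi-Ricci condition goes back to Tanno \cite{Tanno}.

Theorem \ref{seven} follows the linking strategy of Chodosh and Li \cite{CL}, as adapted in \cite{MWY}. We use their slice-and-dice argument one dimension lower, to cut a codimension two cycle in half, and we minimize again after each cut. Covers of bounded asymptotic dimension were used to estimate filling radii by index theory in \cite{WXYZ}.

\begin{rem}
We do not prove all of Conjecture \ref{conj}. For $n=7$, the cases $m=3$ and $m=4$ remain open, as does $m=5$ for groups of exponential dimension growth.
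\end{rem}

\subsection{Organization}
Section \ref{sec:pre} collects background. In Section \ref{sec:liouville} we prove the Liouville estimate and solve \eqref{pde}. Section \ref{sec:diam} bounds the diameter of steep level sets. Theorems \ref{main} and \ref{seven} are proved in Section \ref{sec:main}, and Theorems \ref{mapping} and \ref{classification} in Section \ref{sec:class}.

\section{Preliminaries}\label{sec:pre}

\subsection{Topological Preliminaries}

\begin{prop}[{\cite[Theorem 4.6]{Man}, \cite[Chapter 20]{DK}}]\label{bottleneck}
Suppose a geodesic metric space has the following property for some constant $C$: every path joining the endpoints of a minimizing geodesic passes within distance $C$ of its midpoint. Then the space is quasi-isometric to a tree. A finitely generated group quasi-isometric to a tree is virtually free.
\end{prop}

\begin{prop}[{\cite[Section 2]{CL}, \cite[Section 2.1]{MWY}}]\label{acyclic}
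Let $M^n$ be a closed $m$-acyclic Riemannian manifold, $m\ge2$.
\begin{enumerate}
\item For each $r$ there is $R$ such that every cycle of dimension at least $n-m+1$ in a ball of radius $r$ in $\overline M$ bounds in the concentric ball of radius $R$.
\item For each $L$, some $(n-2)$-cycle in $\overline M$ does not bound in its $L$-neighborhood.
\end{enumerate}
\end{prop}

\subsection{Preliminaries on Graphs}

Until Section \ref{sec:seven}, $N=\overline M$ is the universal cover of a closed manifold, scaled so that $\biric\ge1$. Put
\[
K=1+\sup|\ric|,\qquad \delta_0=\frac1{4\sqrt n},\qquad \Lambda=\frac{128K}{\delta_0^2},\qquad \eps=\frac1{8\Lambda}.
\]
Positive constants $c,C$ depend only on $M$ and its metric unless we say otherwise. We write $z$ for the height on $N\times\R$ and $B_r(p)$ for balls in $N\times\R$. For each $p$ we fix a smooth function $\rho_p$ on $N\times\R$ with $|\rho_p-d(p,\cdot)|\le1$ and with gradient and Hessian bounded by $C$.

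Curvatures without subscripts are ambient. Let $\nu,e$ be orthonormal vectors on $N\times\R$, and let $s=dz(\nu)^2+dz(e)^2$. Their span has a basis $e_1,\ \sqrt{1-s}\,e_2+\sqrt s\,\bd_z$ with $e_1,e_2\in TN$ orthonormal. Hence
\begin{equation}\label{product}
\biric(\nu,e)=(1-s)\biric(e_1,e_2)+s\ric(e_1,e_1)\ge1-Ks.
\end{equation}

\begin{defn}
Let $T\ge1$ and $0<\tau\le1/(2T)$. Let $U,F$ be functions on $N$, bounded together with all their derivatives, with $|DF|\le T$. The graph $\Sigma$ of $U$ is \emph{admissible} if \eqref{pde} holds and $\delta=\tau(z-F)$ satisfies $|\delta|\le\delta_0$ on $\Sigma$.
\end{defn}

The operators $\nabla$ and $\Delta$ are those of $\Sigma$. Let $\nu$ be the upward normal, $A=D^2U/W$ the second fundamental form, and $H$ its trace. Set
\[
u=dz(\nu)=1/W,\qquad \sigma=\Lambda\delta,\qquad V=|A|^2+\ric(\nu,\nu),\qquad \cL=\Delta+\sigma\la\nabla z,\nabla\,\cdot\,\ra.
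\]
Equation \eqref{pde} reads $H=\delta+\sigma u$. We have
\begin{equation}\label{identities}
\nabla^2z=uA,\qquad |\nabla z|^2=1-u^2,\qquad |\la\nabla F,\nabla z\ra|\le Tu,\qquad |\nabla\delta|\le2\tau T.
\end{equation}
Since $H$ and $\sigma$ are bounded, $|\cL\varphi|\le C$ for any ambient function $\varphi$ whose gradient and Hessian are bounded by $C$.

\begin{lem}\label{basic}
An admissible graph satisfies $W\le2K/\tau$ and $\cL z=\sigma+\delta u$. Moreover, there is a function $q$ with $-C\tau T\le q\le C$ such that
\begin{equation}\label{jacobi}
\cL u+(V+q)u=0,\qquad \cL\log W=|\nabla\log W|^2+V+q.
\end{equation}
\end{lem}

\begin{proof}
The formula for $\cL z$ follows from \eqref{identities}. Since $\bd_z$ is parallel, $\Delta u+Vu+\la\nabla H,\nabla z\ra=0$. This is \eqref{jacobi} with
\[
q=\tau W(1+\Lambda u)\big(1-u^2-\la\nabla F,\nabla z\ra\big).
\]
Suppose $\inf u<1/(4T)$. The Omori--Yau principle gives points along which $u\to\inf u$ and $\liminf\cL u\ge0$. At these points eventually $qu\ge\tau/2$, while $V\ge-K$. Thus $\inf u\ge\tau/(2K)$. This bound also holds if $\inf u\ge1/(4T)$. The bounds on $q$ follow.
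\end{proof}

\subsection{Limits of Graphs}

For $p\in\Sigma$, let $\Sigma(p,R)$ be the component of $\Sigma\cap B_R(p)$ containing $p$. The vertical extension of $\nu$ is a unit vector field with bounded divergence. Admissible graphs are therefore almost minimizing boundaries, with uniform constants. We use the following standard facts; see \cite[Appendix A]{Eich} and \cite{Simon}.

Let $\Sigma_j$ be admissible and let $p_j\in\Sigma_j$ converge to $p$. A subsequence converges, locally in Hausdorff distance and as measures, to an almost minimizing boundary $\Sigma_\infty$. All these hypersurfaces have area at most $Cs^n$ in balls of radius $s\le1$. The tangent cones of $\Sigma_\infty$ are area minimizing boundaries, and its singular set is closed and of Hausdorff dimension at most $n-7$. Near regular points the convergence is $C^{1,\alpha}$, with a single sheet.

\begin{lem}\label{components}
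The component $\Sigma^\circ$ of $\Sigma_\infty$ through $p$ is relatively open and has connected regular part. For every $R>0$, the sets $\Sigma_j(p_j,R)$ accumulate only on $\Sigma^\circ$. Along a subsequence, they contain points converging to a regular point.
\end{lem}

\begin{proof}
The singular set has zero $(n-1)$-dimensional measure. Hence each component of $\reg\Sigma_\infty$ is a varifold of bounded mean curvature and a current without boundary. By monotonicity, these components form a locally finite family. If the closures of two of them met, a tangent cone at a common point would be a sum of two non-zero stationary integral varifolds. This contradicts the constancy theorem, since the cone has multiplicity one and connected regular part \cite{BG}.

The second assertion holds because limits of continua are connected. For the third, monotonicity gives $\Sigma_j(p_j,s)$ area at least $cs^n$ for small $s$, and this area cannot concentrate on the singular set.
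\end{proof}

We also use the Poincar\'e and mean value inequalities for submanifolds of bounded mean curvature \cite[Sections 17--18]{Simon}. They apply after embedding $M$ isometrically in Euclidean space. For small $s$ and Lipschitz $v\ge0$ on an admissible graph, they give
\begin{align}
\int_{B_{cs}(p)}v&\le Cs\int_{B_s(p)}|\nabla v| &&\text{if }|\{v>0\}\cap B_s(p)|\le cs^n,\label{poincare}\\
v(p)&\le C(s)\Big(1+\int_{B_s(p)}v\Big) &&\text{if }\Delta v\ge-C.\label{mean}
\end{align}

\section{A Liouville Type Theorem}\label{sec:liouville}

We first show that bounded $\cL$-harmonic functions are nearly constant where $\delta$ stays away from zero.

\begin{theorem}\label{gradient}
There are constants $\eta,C>0$ with the following property. Let $\Sigma$ be admissible with $\tau T$ sufficiently small, and let $p\in\Sigma$ and $r\ge3$. Suppose that $\delta\ge\delta_0/2$, $\cL f=0$ and $|f|\le1$ on a neighborhood of $\Sigma\cap\overline B_r(p)$. Then
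\[
|\nabla f|(p)\le C\tau^{-1}e^{-\eta r}.
\]
\end{theorem}

\begin{proof}
Where $w=|\nabla f|>0$, put
\[
e=\nabla f/w,\qquad Y=\nabla\log w,\qquad \alpha=dz(e),\qquad a=A(e,e),\qquad b=H-a.
\]
Since $\Delta f=-\sigma\alpha w$, the trace of $\nabla^2f$ on $e^\perp$ is $-w(\sigma\alpha+\la Y,e\ra)$. Therefore
\[
w^{-2}|\nabla^2f|^2\ge|Y|^2+\tfrac1n(\sigma\alpha+\la Y,e\ra)^2.
\]
By the Gauss equation and \eqref{identities},
\[
\ric_\Sigma(e,e)-\la\nabla_e(\sigma\nabla z),e\ra\ge\ric(e,e)-\sec(\nu,e)+(H-\sigma u)a-|Ae|^2-C\tau T.
\]
Here $H-\sigma u=\delta$. The Bochner formula for $\cL$ and \eqref{jacobi} now give
\begin{equation}\label{bochner}
\begin{aligned}
\cL\log(wW^{1-\eps})\ge{}&\biric(\nu,e)-\eps K-C\tau T\\
&+\big[(1-\eps)|A|^2-|Ae|^2+\delta a\big]\\
&+\big[(1-\eps)|\nabla\log W|^2-|Y|^2+\tfrac1n(\sigma\alpha+\la Y,e\ra)^2\big].
\end{aligned}
\end{equation}
We have $a^2\le2H^2+2b^2$ and $0<H\le2\Lambda\delta$. Hence the first bracket is at least
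\[
-\eps a^2+\frac{b^2}n+\delta(H-b)\ge\delta H-2\eps H^2+\frac{b^2}{2n}-\delta b\ge\frac{\delta H}2-\frac{n\delta^2}2\ge Ku^2-\frac1{32}.
\]
The last step uses $\delta H\ge\Lambda\delta^2u\ge32Ku$.

Consider an interior maximum of $Q=wW^{1-\eps}e^\psi$, where $\psi$ will be chosen below. There $(1-\eps)\nabla\log W=-Y-\nabla\psi$, so
\[
(1-\eps)|\nabla\log W|^2\ge(1+\eps)|Y+\nabla\psi|^2\ge(1+\eps/2)|Y|^2-C_1|\nabla\psi|^2.
\]
Since $\eps/2\le1/n$, the second bracket is at least
\[
\frac\eps4\sigma^2\alpha^2-C_1|\nabla\psi|^2\ge K\alpha^2-C_1|\nabla\psi|^2.
\]
By \eqref{product}, $\biric(\nu,e)\ge1-K(u^2+\alpha^2)$. Thus, for $\tau T$ small, \eqref{bochner} gives
\begin{equation}\label{atmax}
0\ge\tfrac12+\cL\psi-C_1|\nabla\psi|^2
\end{equation}
at the maximum.

Take $\zeta=e^{-\eta\rho_p}-e^{-\eta(r-1)}$ with $0<\eta\le1$, and put $\psi=\log\zeta+f^2/(8C_1)$ on $\{\zeta>0\}$. We may assume $w(p)>0$. Then $Q$ has a positive interior maximum on this set. Since $\cL f^2=2w^2$, inequality \eqref{atmax} implies that, at the maximum,
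\[
\frac12+\frac{w^2}{8C_1}\le C_2\eta\Big(\frac{e^{-\eta\rho_p}}{\zeta}\Big)^2,
\]
where $C_2\ge1$ does not depend on $\eta$. Choose $\eta=1/(8C_2)$. Then $e^{-\eta\rho_p}\ge2\zeta$, which means $e^{-\eta\rho_p}\le2e^{-\eta(r-1)}$. The same inequality gives $w\zeta\le Ce^{-\eta\rho_p}$. As $W\le2K/\tau$, we obtain $\max Q\le C\tau^{-1}e^{-\eta r}$. Finally, $\zeta(p)\ge c$ and $W(p)\ge1$.
\end{proof}

We use this to show that the bound $|\delta|\le\delta_0$ improves itself.

\begin{prop}\label{strict}
For each $T\ge1$ there is $\tau_0(T)>0$ such that every admissible graph with $\tau\le\tau_0(T)$ satisfies $\sup_\Sigma|\delta|<\delta_0$.
\end{prop}

\begin{proof}
In this proof constants may depend on $T$, and $\tau$ is sufficiently small in terms of $T$. Suppose $\sup|\delta|=\delta_0$. We may change the signs of both $U$ and $F$, and add a common constant to them. So we can assume that $\delta(p_0)\ge\delta_0-\tau$ at a point $p_0=(x_0,0)\in\Sigma$. With $F_0=F-F(x_0)$, it follows that
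\begin{equation}\label{speed}
z-F_0\le1\quad\text{on }\Sigma.
\end{equation}
Put $r=\tau^{-1/4}$. On $\Sigma\cap B_{2r^3}(p_0)$ we have $\delta\ge\delta_0/2$ and $\cL z\ge\sigma\ge4$. Fix a constant $\kappa\in(0,1)$ so that $\cL(z-\kappa\rho_p)\ge1$ there for every $p$. Choose a smooth compact domain $\Omega\subset\Sigma$ with
\[
\Sigma\cap B_{r^3}(p_0)\cap\{z\le r^2\}\subset\Omega\subset B_{2r^3}(p_0)\cap\{z\le r^2+1\}.
\]

\emph{Step 1: a path toward the top of $\Omega$.} Let $\xi=z-\kappa\rho_{p_0}$. Given $p_i\in\Sigma\cap B_{r^3}(p_0)$ lying over $x_i\in N$, let $G_i$ be the graph over the closed $\tau$-ball about $x_i$. For a small constant $c$, the function $\xi-c\,d_N(x_i,\cdot)^2$ is $\cL$-subharmonic on $G_i$. So there is $p_{i+1}\in\bd G_i$ with $\xi(p_{i+1})\ge\xi(p_i)+c\tau^2$. By the slope bound, every point of $G_i$ is joined to $p_i$ by a path of length at most $2K$.

Continue until the height first reaches $r^2-3r$, at a point $y$. Up to that time $-1\le\xi(p_i)\le r^2$ and $\kappa\rho_{p_0}(p_i)\le r^2$. Thus the points stay in $B_{Cr^2}(p_0)$, and the process stops after at most $Cr^2\tau^{-2}$ steps. We obtain a path from $p_0$ to $y$ of length at most $Cr^2\tau^{-2}$, contained in $B_{Cr^2}(p_0)\cap\{z\le r^2-2r\}$.

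\emph{Step 2: a harmonic function.} Let $R=8r/\kappa$. Solve $\cL f=0$ in $\Omega$ with smooth boundary values in $[0,1]$ that equal $1$ on $B_R(y)$ and vanish outside $B_{R+1}(y)$. The function
\[
\beta=r^2+2-z+\kappa\rho_y
\]
is $\cL$-superharmonic on $\Omega$. It satisfies $\beta\ge\kappa\,d(y,\cdot)$ and $\beta(y)\le4r$. The maximum principle gives $1-f\le\beta/(8r)$, so $f(y)\ge1/2$.

Theorem \ref{gradient} applies along the path of Step 1 and on $G_0$. Since $r^2\tau^{-3}e^{-\eta r}\to0$ as $\tau\to0$, we conclude that
\begin{equation}\label{lower}
f\ge1/4\quad\text{on }G_0.
\end{equation}

\emph{Step 3: an energy estimate.} Put $X=\sigma\nabla z$. If $v$ is Lipschitz and $vf=0$ on $\bd\Omega$, then integrating $v^2f\cL f=0$ by parts gives
\begin{equation}\label{energy}
\int_\Omega f^2\Big(v\la X,\nabla v\ra+\tfrac12v^2\div X-|\nabla v|^2\Big)=-\int_\Omega|\nabla(vf)|^2\le0.
\end{equation}
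Let $\gamma=\delta_0/(4(1+T)^2)$ and $\psi=\gamma(z/2-F_0)$. By \eqref{identities},
\[
\div X\ge\sigma\delta u-C\tau,\qquad
\la X,\nabla\psi\ra\ge\gamma\sigma\big(\tfrac12-(1+T)u\big),\qquad
|\nabla\psi|^2\le\gamma/2.
\]
Since $\gamma(1+T)\le\delta/2$ and $\sigma\ge4$, we get
\[
\la X,\nabla\psi\ra+\tfrac12\div X-|\nabla\psi|^2\ge\gamma\quad\text{on }\Omega.
\]
Use $v=\chi e^\psi$ in \eqref{energy}, where $\chi$ is a $1$-Lipschitz cutoff that vanishes on $B_{R+1}(y)$ and equals $1$ outside $B_{R+2}(y)$. This gives
\[
\gamma\int_{\Omega\setminus B_{R+2}(y)}f^2e^{2\psi}\le C\int_{\Sigma\cap B_{R+2}(y)}e^{2\psi}.
\]
The set $G_0$ misses $B_{R+2}(y)$ and has area at least $c\tau^n$, and $|\psi|\le C$ on it. By \eqref{lower}, the left side is at least $c\tau^n$.

On $\Sigma\cap B_{R+2}(y)$ we have $z\ge r^2-Cr$, and \eqref{speed} gives $2\psi\le\gamma(2-z)$. This set has area at most $C\tau^{-1}e^{Cr}$, by the slope bound and volume comparison in $N$. Hence
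\[
c\tau^n\le C\tau^{-1}e^{Cr-\gamma r^2},
\]
which is false for small $\tau$.
\end{proof}

\begin{corollary}\label{existence}
Let $F\in C_c^\infty(N)$ satisfy $|DF|\le T$, and let $\tau\le\tau_0(T)$. Then \eqref{pde} has a solution with admissible graph. In particular, $|U-F|\le\delta_0/\tau$.
\end{corollary}

\begin{proof}
Consider the set of $t\in[0,1]$ for which the equation with data $tF$ has a solution in $C_b^{2,\alpha}(N)$ with $\sup|\delta|<\delta_0$. It contains $0$, and such solutions are admissible by elliptic regularity.

The linearized operator is uniformly elliptic, with zeroth order coefficient $-\tau(1+\Lambda u)\le-\tau$. It is therefore an isomorphism $C_b^{2,\alpha}\to C_b^{0,\alpha}$, and the set is open.

Lemma \ref{basic} and interior estimates \cite[Chapters 6 and 13]{GT} bound all derivatives of the solutions uniformly in $t$. A local limit of solutions is thus admissible, and Proposition \ref{strict} shows that the set is closed.
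\end{proof}

\section{Diameter Estimates}\label{sec:diam}

The goal of this section is the following.

\begin{theorem}\label{diameter}
There are $W_1\ge1$ and $D,\theta>0$ with the following property. If the graph of $U$ is admissible with $\tau T\le\theta$, and $W(x)\ge W_1$, then the path component of $x$ in $\{U=U(x)\}$ has diameter at most $D$.
\end{theorem}

We argue by compactness. Throughout this section, $\Sigma_j$ are admissible graphs with $\tau_jT_j\to0$, and $p_j\in\Sigma_j$. After deck transformations, vertical translations and passage to a subsequence, $p_j\to p$ and $\Sigma_j\to\Sigma_\infty$. The functions $\delta_j$ converge locally uniformly to a constant $\delta$ with $|\delta|\le\delta_0$. By Schauder estimates, the convergence at regular points is $C^2$, and $\reg\Sigma_\infty$ is smooth.

The coefficients of \eqref{jacobi} are bounded near compact subsets of $\reg\Sigma^\circ$, so the Harnack inequality holds there. The next lemma covers the case that $p$ is singular.

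\begin{lem}\label{harnack}
Suppose $p_j'\in\Sigma_j$ converges to a regular point of $\Sigma^\circ$. Then $W(p_j)/W(p_j')$ is bounded.
\end{lem}

\begin{proof}
Fix a small $s$ such that $\overline B_{3s}(p)$ meets no other component of $\Sigma_\infty$. As $\reg\Sigma^\circ$ is connected, the Harnack inequality bounds $W/W(p_j')$ near each compact subset of it. Hence, for some fixed $k$ and all large $j$, the function
\[
v_j=\big(\log W-\log(kW(p_j'))\big)_+
\]
satisfies the hypothesis of \eqref{poincare} in $B_s(p_j)$. By \eqref{jacobi}, $\Delta\log W\ge\frac12|\nabla\log W|^2-C$. Testing this with the square of a cutoff bounds $\int_{B_s(p_j)}|\nabla v_j|^2$. It also gives $\Delta v_j\ge-C$. Now \eqref{poincare} and \eqref{mean} bound $v_j(p_j)$.
\end{proof}

Suppose from now on that $W(p_j)\to\infty$. By Lemma \ref{harnack}, $\bd_z$ is tangent to $\reg\Sigma^\circ$. As $\Sigma^\circ$ is a cycle, the homotopy formula shows that it is invariant under vertical translations. Thus $\Sigma^\circ=S\times\R$, and we call $S\subset N$ the \emph{limit wall} at $(p_j)$.

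The set $S$ is closed and connected. Its regular part is a connected hypersurface of constant mean curvature $\delta$, and its singular set has dimension at most $n-8$. Balls of radius $s\le1$ centered on $S$ contain area between $cs^{n-1}$ and $Cs^{n-1}$. By unique continuation, two limit walls that share an open piece are equal.

\begin{lem}\label{compact}
Let $S$ be a limit wall. Suppose there is a locally Lipschitz function $v\ge1$ on $\reg S$ with $\Delta_Sv+Vv\le0$ weakly, where $V=|A_S|^2+\ric(\nu,\nu)$. Then $S$ is compact.
\end{lem}

\begin{proof}
All integrals and derivatives are taken on $\reg S$. For a unit tangent vector $e$, put $b=\delta-A_S(e,e)$. The Gauss equation gives
\[
\ric_S(e,e)+V\ge\biric(\nu,e)+b^2/n+\delta(\delta-b)\ge1/2.
\]
Fix a non-negative $\omega\in C_c^\infty(\reg S)$ with $\int\omega=1$. For $\mu>0$, let $f\in H_0^1(\reg S)$ solve $\mu f-\Delta f=\omega$. Then $0\le f\le\mu^{-1}\sup\omega$ and $w=|\nabla f|\in L^2$. Where $w>0$, the formulas of Bochner and Kato give $\Delta w+Vw\ge w/2-|\nabla\omega|$. So $J=w/v$ satisfies
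\[
\div(v^2\nabla J)\ge\tfrac12vw-v|\nabla\omega|
\]
weakly on that set. Test this with $\chi^2(1-t/J)_+$, where $t>0$ and $0\le\chi\le1$ has compact support in $\reg S$. Young's inequality gives
\begin{equation}\label{truncated}
\frac12\int\chi^2v\,(w-tv)_+\le\int v|\nabla\omega|+\frac1t\int w^2|\nabla\chi|^2.
\end{equation}

We can let $\chi\to1$ so that the last integral tends to zero. At infinity this holds because $w\in L^2$. Near the singular set, boundedness of $f$ and Caccioppoli's inequality give $\int_{B_s}w^2\le C_\mu s^{n-3}$. Cover a compact part of $\sing S$ by small balls of radii $s_i$ with $\sum s_i^{n-5}$ arbitrarily small. The minimum of the usual cutoffs for these balls contributes at most $C_\mu\sum s_i^{n-5}$.

Now let $t\to0$ in \eqref{truncated}. Since $v\ge1$, we obtain
\[
\int|\nabla f|\le C_0:=2\int v|\nabla\omega|,
\]
and $C_0$ does not depend on $\mu$. Choose a boundedly supported Lipschitz function $\chi$ with $\chi=1$ on the support of $\omega$ and $|\nabla\chi|\le1/(2C_0)$. The cutoffs above show that it is a valid test function, so
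\[
\int\chi\,\mu f=1-\int\la\nabla\chi,\nabla f\ra\ge\frac12.
\]
On the other hand, $\|\mu f\|_{L^2}\le\|\omega\|_{L^2}$ and $\|\nabla(\mu f)\|_{L^2}^2\le\mu\|\omega\|^2_{L^2}$. As $\mu\to0$, a subsequence of $\mu f$ therefore converges weakly in $L^2$ to a non-zero constant. Hence $S$ has finite area, and the lower area bound for balls makes it compact.
\end{proof}

\begin{lem}\label{almostmax}
There is $R\ge1$ such that the limit wall at $(p_j)$ is compact whenever $W\le2W(p_j)$ on $\Sigma_j(p_j,R)$ for all $j$.
\end{lem}

\begin{proof}
Suppose first that the bound holds on $\Sigma_j(p_j,R_j)$ with $R_j\to\infty$. By Lemmas \ref{components} and \ref{harnack}, the functions $2W(p_j)u$ subconverge on $\reg S\times\R$ to a function $\hat u\ge1$. By \eqref{jacobi},
\[
\Delta_S\hat u+\hat u_{zz}+\sigma\hat u_z+(V+q)\hat u=0,\qquad 0\le q\le C.
\]
Elliptic estimates bound $|\nabla\log\hat u|$ locally on $\reg S$, uniformly in $z$. So $v=\inf_z\hat u(\cdot,z)$ is locally Lipschitz. It is the infimum of the vertical translates of $\hat u$, so it is a weak supersolution, and it does not depend on $z$. Lemma \ref{compact} shows that $S$ is compact.

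Now suppose that no fixed $R$ works. For each $R$ there is then a sequence with unbounded limit wall. Far enough along it, $\Sigma_j$ contains a path from $p_j$ that reaches distance $R$ and stays within height $1$ of $p_j$. A diagonal sequence satisfies the hypothesis of the first paragraph and has an unbounded limit wall. This is a contradiction.
\end{proof}

It remains to remove the assumption that $W$ is almost maximal at $p_j$.

\begin{prop}\label{allcompact}
Every limit wall is compact.
\end{prop}

\begin{proof}
Let $R$ be as in Lemma \ref{almostmax}. Starting from $p_j^0=p_j$, choose
\[
p_j^{i+1}\in\Sigma_j(p_j^i,R)\quad\text{with}\quad W(p_j^{i+1})>2W(p_j^i)
\]
for as long as possible. Since $W$ is bounded on $\Sigma_j$, this stops at some index $k_j$. Normalize so that $p_j^{k_j}$ converges. The limit wall $S$ at these points is compact by Lemma \ref{almostmax}. We show that $S$ is also the limit wall at $(p_j)$, with only vertical translations allowed from now on.

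Let $e_j(i)$ be the supremum of the distance to $S\times\R$ over $\Sigma_j(p_j^i,1)$. By unique continuation, $e_j(i_j)\to0$ if and only if every subsequential limit wall at $(p_j^{i_j})$ is $S$.

Fix a small closed disc $\mathcal D\subset\reg S$ and a thin normal tube over it. Put $R'=\diam S+2$, and consider the slice of $\Sigma_j(p_j^i,R')$ at the height of $p_j^i$. If its part in the tube is a normal graph over $\mathcal D$, denote the graph function by $\varphi_j^i$.

We claim that there are $e_0,C>0$, depending on the sequence, with the following property. If $j$ is large, $i\ge1$ and $e_j(i)<e_0$, then $\varphi_j^i$ and $\varphi_j^{i-1}$ are defined, and
\begin{equation}\label{displacement}
\sup_{\mathcal D}|\varphi_j^i-\varphi_j^{i-1}|\le Cu(p_j^i).
\end{equation}
Indeed, take any sequence of indices with $j\to\infty$ and $e_j(i)\to0$. By Lemma \ref{components}, both $p_j^i$ and $p_j^{i-1}$ converge to the component $S\times\R$. Both slices then lie in the single sheet converging to $\mathcal D\times[-R-1,R+1]$. The vertical derivative of its graph function is comparable to $u$. By Lemma \ref{harnack} and the Harnack inequality, this derivative is $O(u(p_j^i))$. So \eqref{displacement} holds along a subsequence, and the claim follows by contradiction.

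Let $i_j\ge0$ be the least index such that $e_j(i)<e_0$ for all $i_j<i\le k_j$. Since $u(p_j^i)\le2^{-i}u(p_j)$, summing \eqref{displacement} gives
\[
\sup_{\mathcal D}|\varphi_j^{i_j}|\le\sup_{\mathcal D}|\varphi_j^{k_j}|+Cu(p_j)\longrightarrow0.
\]
Every limit wall at $(p_j^{i_j})$ therefore contains $\mathcal D$, and so equals $S$. Thus $e_j(i_j)\to0$. By minimality, $i_j=0$ for large $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{diameter}]
If the theorem fails, there are admissible graphs with $\tau_jT_j\to0$ and points $p_j$ with $W(p_j)\to\infty$, from which horizontal paths in $\Sigma_j$ reach distances tending to infinity. The limit wall at $(p_j)$ is then unbounded, contrary to Proposition \ref{allcompact}.
\end{proof}

\section{Proof of the Main Theorem and of Theorem \ref{seven}}\label{sec:main}

\subsection{The Bi-Ricci Curvature Case}

\begin{proof}[Proof of Theorem \ref{main}]
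Let $W_1,D,\theta$ be as in Theorem \ref{diameter}. Fix $T=4W_1$ and $\tau\le\min(\tau_0(T),\theta/T)$. Put $B=\delta_0/\tau$ and choose $L>2B/W_1$. We verify the hypothesis of Proposition \ref{bottleneck} with constant $L+D$. Geodesics of length at most $L$ need no argument.

Let $\gamma$ be a longer minimizing geodesic in $N$, from $x$ to $y$, and let $I$ be its middle segment of length $L$. Smoothing a function of $d(x,\cdot)$ gives $F\in C_c^\infty(N)$ with $|DF|\le T$, such that $F=2W_1L$ on the part of $\gamma$ before $I$ and $F=0$ on the part after $I$. Let $U$ be given by Corollary \ref{existence}, so that $|U-F|\le B$.

For $s$ in the interval $(B,2W_1L-B)$, the level set $\{U=s\}$ meets $\gamma$ only in $I$. This interval has length greater than $W_1L$. The values of $U$ on $I\cap\{W<W_1\}$ form a set of measure at most $W_1L$. So we can choose $s$ in the interval, regular for both $U$ and $U\circ\gamma$, such that $W\ge W_1$ at every point of $\gamma\cap\{U=s\}$.

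Since $U(x)>s>U(y)$, some component $\Gamma$ of $\{U=s\}$ meets $\gamma$ an odd number of times. By Theorem \ref{diameter}, $\Gamma$ is a closed hypersurface of diameter at most $D$. As $N$ is simply connected, every path from $x$ to $y$ meets $\Gamma$. Every such path therefore passes within $L+D$ of the midpoint of $\gamma$.

Thus $N$ is quasi-isometric to a tree, and $\pi_1(M)$ is virtually free. If $\pi_1(M)$ is finite, then $H_n(N;\Z)\ne0$. Otherwise $N$ has at least two ends, and $H_{n-1}(N;\Z)\cong H_c^1(N;\Z)\ne0$.
\end{proof}

\subsection{The Case $n=7$ and $m=5$}\label{sec:seven}

Let $X$ be a Riemannian manifold with a weight $e^\phi$, and let $\Pi$ be a tangent $2$-plane. Put
\[
\cS(\Pi)=\tfrac12\operatorname{Scal}_X-\sec_X(\Pi)-\Delta\phi-\tfrac12|\nabla\phi|^2.
\]
For $\phi=0$ and $\dim X=n$, this is $C_{n-2}(\Pi^\perp)$. For $\dim X=3$, it is the conformal Ricci curvature of Shen and Ye. By their theorem \cite{SY2}, a complete $3$-manifold with $\cS\ge1$ has diameter at most $\sqrt2\,\pi<5$. Applied to the universal cover, this also shows that its fundamental group is finite.

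\begin{lem}\label{descent}
Let $X$ be oriented, with $4\le\dim X\le7$ and $\cS\ge\lambda$.
\begin{enumerate}
\item A two-sided stable weighted minimal hypersurface of $X$ has a weight with $\cS\ge\lambda$.
\item Let $\psi$ be $1$-Lipschitz on $X$, with $\psi^{-1}[0,10]$ compact. There is a smooth region $\Omega$ with $\{\psi\le0\}\subset\Omega\subset\{\psi<10\}$ whose boundary has a weight with $\cS\ge\lambda-1$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Sigma$ be a stable solution of $H+\bd_\nu\phi=h$. Stability gives $v>0$ on $\Sigma$ with
\[
\Delta_\Sigma v+\la\nabla\phi,\nabla v\ra+\big(|A|^2+\ric(\nu,\nu)-\nabla_X^2\phi(\nu,\nu)+\bd_\nu h\big)v\le0.
\]
Give $\Sigma$ the weight $e^\phi v$. We have
\begin{gather*}
\Delta_\Sigma\phi=\Delta_X\phi-\nabla_X^2\phi(\nu,\nu)-H\bd_\nu\phi,\\
\operatorname{Scal}_\Sigma=\operatorname{Scal}_X-2\ric(\nu,\nu)+H^2-|A|^2,\qquad
\sec_\Sigma(\Pi)\le\sec_X(\Pi)+\tfrac12|A|^2.
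\end{gather*}
These combine to give
\[
\cS_\Sigma(\Pi)\ge\cS_X(\Pi)+\tfrac12h^2+\bd_\nu h.
\]
Taking $h=0$ proves (1). For (2), take a tangent function of a smoothing of $\psi$. This gives $h$ with $|\nabla h|\le1+h^2/2$, tending to $+\infty$ and $-\infty$ at the two sides of a band in $\{0<\psi<10\}$. Let $\Omega$ be the corresponding $\mu$-bubble \cite{Zhu1,CL}.
\end{proof}

Now let $M^7$ be $5$-acyclic with $C_5\ge4$. Chains are integral currents, and $\mathcal N_r$ denotes the $r$-neighborhood in $\overline M$. The next lemma is a version of slice-and-dice that needs no free boundary problem.

\begin{lem}\label{fill}
There is $R$ such that every closed oriented $4$-manifold $Y\subset\overline M$ having a weight with $\cS\ge2$ bounds in $\mathcal N_R(Y)$.
\end{lem}

\begin{proof}
We may assume $Y$ is connected. Choose a maximal family of disjoint, closed, connected, two-sided, stable weighted minimal hypersurfaces with connected complement. There are at most $b_1(Y)$ of these \emph{slices}. Each has diameter less than $5$ and finite fundamental group. Let $\hat Y$ be $Y$ cut open along them.

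We claim that $H^1(\hat Y;\Z)\cong H_3(\hat Y,\bd\hat Y)$ vanishes. Since $H_2(\bd\hat Y)=0$, a non-zero class would come from $H_3(\hat Y)$. Minimize weighted area in this absolute class. By the maximum principle, each component of the minimizer is a boundary component or lies in the interior. Some interior component is non-separating, contrary to maximality.

Glue copies of $\hat Y$ along a tree to form a cover $Y'$ of $Y$. Then $H^1(Y';\Z)=0$, so every closed connected two-sided hypersurface separates $Y'$. Fix $o\in Y'$. For $j\ge1$, Lemma \ref{descent} gives regions
\[
B_{20j}(o)\subset\Omega_j\subset B_{20j+10}(o),
\]
which we may take to be connected, whose boundary components $\Gamma$ have diameter less than $5$. Let $D_\Gamma$ be the side of $\Gamma$ not containing $o$. For $\Gamma\subset\bd\Omega_j$, the piece $D_\Gamma\cap\Omega_{j+1}$ lies within distance $30$ of $\Gamma$, because a shortest path to $\Omega_j$ must end on $\Gamma$. Together with $\Omega_1$, these pieces partition $Y'$ into sets of uniformly bounded diameter.

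Fix one copy $\hat Y\subset Y'$. After a small perturbation, all the $\Gamma$ are transverse to $\bd\hat Y$. On each oriented component $S$ of $\bd\hat Y$, choose a point $x_S$ lying on no $\Gamma$. The $3$-cycle
\[
c_\Gamma=\bd(D_\Gamma\cap\hat Y)-\sum_{x_S\in D_\Gamma}S
\]
is supported on $\Gamma$ and on the components $S$ that meet $\Gamma$. So it has diameter at most $15$. For each piece $P$,
\[
\bd(P\cap\hat Y)=\sum_{\Gamma\subset\bd P}\pm c_\Gamma+\sum_{x_S\in P}S.
\]
Project to $Y\subset\overline M$. Each $c_\Gamma$ and each slice now occurs twice, with opposite signs. Fill these $3$-cycles by Proposition \ref{acyclic}(1), and use the fillings to cap off the pieces. This writes $Y$ as a finite sum of uniformly bounded $4$-cycles near $Y$. Proposition \ref{acyclic}(1) fills these as well.
\end{proof}

\begin{lem}\label{cut}
There is $C$ with the following property. Let $\zeta$ be a $5$-cycle in $\overline M$ with compact support $Z\subset E'\cup E''$. Then $\zeta$ is homologous in $\mathcal N_C(Z)$ to a sum of two cycles, supported in $\mathcal N_C(E')$ and $\mathcal N_C(E'')$ respectively.
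\end{lem}

\begin{proof}
Since $H_5(\overline M;\Z)=0$ and $\overline M$ has bounded geometry, $\zeta$ bounds a compactly supported area minimizing current. Away from $Z$, this current is a smooth oriented stable minimal hypersurface with locally constant multiplicity. It has a weight with $\cS\ge4$. Apply Lemma \ref{descent}(2) to it with $\psi=d(\cdot,Z)-1$. We find that $\zeta$ is homologous in $\mathcal N_{11}(Z)$ to a closed $5$-manifold $X$, with multiplicities, on which $\cS\ge3$.

Apply the lemma again on $X$, with $\psi=d(\cdot,E')-12$. The resulting region $\Omega$ lies in $\mathcal N_{22}(E')$, and $X\setminus\Omega$ lies in $\mathcal N_{11}(E'')$. By Lemma \ref{fill}, each component of $\bd\Omega$ bounds in its $R$-neighborhood. Cap off $\Omega$ and $X\setminus\Omega$ with these fillings.
\end{proof}

\begin{proof}[Proof of Theorem \ref{seven}]
Suppose $C_5>0$, and scale so that $C_5\ge4$. Let $C$ be as in Lemma \ref{cut}. By the growth hypothesis, there are $r$ and an integer $\ell$ with $k(r)\le2^\ell$ and $2\ell C<r$. Write $\overline M=E_1\cup\dots\cup E_{2^\ell}$, where each $E_i$ is a union of uniformly bounded sets at mutual distance greater than $r$.

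Let $\zeta$ be any $5$-cycle, with support $Z$. Apply Lemma \ref{cut} in $\ell$ rounds, halving the list of indices in each round. This shows that $\zeta$ is homologous in $\mathcal N_{\ell C}(Z)$ to $\sum\zeta_i$, with $\zeta_i$ supported in $\mathcal N_{\ell C}(E_i)$. Since $2\ell C<r$, each $\zeta_i$ is a sum of cycles of uniformly bounded diameter. By Proposition \ref{acyclic}(1), $\zeta$ bounds in a neighborhood of $Z$ whose radius does not depend on $\zeta$. This contradicts Proposition \ref{acyclic}(2).
\end{proof}

\section{Mapping Version and Classification}\label{sec:class}

\begin{proof}[Proof of Theorem \ref{mapping}]
Let $\mathcal A$ be a $\mathbb Q[\pi_1M]$-module, and consider
\[
H^2(\pi_1M;\mathcal A)\longrightarrow H^2(M;\mathcal A)\longrightarrow H^2(M';\mathcal A).
\]
The first map is always injective. The second is injective by Poincar\'e duality, since the degree is non-zero. The composition factors through $H^2(\pi_1M';\mathcal A)$, which vanishes because $\pi_1M'$ is virtually free. So $\pi_1M$ has rational cohomological dimension at most one. By Dunwoody's theorem \cite{Dun}, it is virtually free. As in the proof of Theorem \ref{main}, $M$ is then not $2$-acyclic.
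\end{proof}

\begin{proof}[Proof of Theorem \ref{classification}]
For (2), Theorem \ref{main} provides an orientable finite cover with free fundamental group. The conclusion then follows from Gadgil and Seshadri \cite[Theorem 1.3]{GS}.

For (1), it remains to realize a given finitely generated virtually free group $\Gamma$. We use an equivariant form of the connected sum construction in \cite{SY2}. By \cite{KPS}, $\Gamma$ acts cocompactly on a locally finite tree, with finite stabilizers and no inversions. Choose a finite quotient $G$ of $\Gamma$ into which every finite subgroup injects. Let $E$ be a sum of at least four copies of the real regular representation of $G$, including one copy for each orbit of edges.

For a representative oriented edge $e$ of each orbit, let $\xi_e\in E$ be the normalized indicator function of the image of its stabilizer, in the corresponding copy. Extend equivariantly, with $\xi_{\bar e}=-\xi_e$. Edges with a common origin then have distinct vectors. Take one unit sphere of $E$ for each vertex. Join adjacent spheres at the points $\xi_e$ and $\xi_{\bar e}$ by a thin neck $dt^2+f(t)^2g_{S(\xi_e^\perp)}$.

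Use the standard even profile for the positive scalar curvature connected sum of round $3$-spheres. It satisfies $|f'|<1$ and $2ff''<1-f'^2$. Put $a=-f''/f$ and $b=(1-f'^2)/f^2$, so that $b>0$ and $a>-b/2$. In dimension $d\ge3$, every bi-Ricci curvature of the neck is a convex combination of
\[
(d-1)a+(d-2)b\quad\text{and}\quad 2a+(2d-5)b,
\]
and both are positive. We obtain a simply connected manifold $X$ with $\biric\ge c>0$ and a proper cocompact isometric action of $\Gamma$.

Embed $G$ in $SU(k)$, $k\ge2$, and give $SU(k)$ a bi-invariant metric with $\ric\ge\lambda$. Consider an orthonormal pair in $X\times SU(k)$ whose $SU(k)$-components have total squared length $s$. The factor $X$ contributes at least $c-Cs$ to its bi-Ricci curvature. The factor $SU(k)$ contributes at least $\lambda s/2$, because its sectional curvature is non-negative. So the product has positive bi-Ricci curvature once $SU(k)$ is scaled small enough. The diagonal action of $\Gamma$ is free, and $(X\times SU(k))/\Gamma$ is the required manifold.
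\end{proof}

\begin{thebibliography}{99}
\bibitem{AX} G. Antonelli and K. Xu, \emph{New spectral Bishop--Gromov and Bonnet--Myers theorems and applications to isoperimetry}, arXiv:2405.08918.
\bibitem{BG} E. Bombieri and E. Giusti, \emph{Harnack's inequality for elliptic differential equations on minimal surfaces}, Invent. Math. 15 (1972).
\bibitem{BHJ} S. Brendle, S. Hirsch and F. Johne, \emph{A generalization of Geroch's conjecture}, Comm. Pure Appl. Math. 77 (2024).
\bibitem{CL} O. Chodosh and C. Li, \emph{Generalized soap bubbles and the topology of manifolds with positive scalar curvature}, Ann. of Math. 199 (2024).
\bibitem{DS} A. Dranishnikov and M. Sapir, \emph{On the dimension growth of groups}, J. Algebra 347 (2011).
\bibitem{DK} C. Dru\c tu and M. Kapovich, \emph{Geometric Group Theory}, Amer. Math. Soc., 2018.
\bibitem{Dun} M. Dunwoody, \emph{Accessibility and groups of cohomological dimension one}, Proc. London Math. Soc. 38 (1979).
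\bibitem{Eich} M. Eichmair, \emph{The Plateau problem for marginally outer trapped surfaces}, J. Differential Geom. 83 (2009).
\bibitem{GS} S. Gadgil and H. Seshadri, \emph{On the topology of manifolds with positive isotropic curvature}, Proc. Amer. Math. Soc. 137 (2009).
\bibitem{GT} D. Gilbarg and N. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, Springer, 2001.
\bibitem{Ilm} T. Ilmanen, \emph{Elliptic regularization and partial regularity for motion by mean curvature}, Mem. Amer. Math. Soc. 108 (1994).
\bibitem{KV} V. Kaimanovich and A. Vershik, \emph{Random walks on discrete groups: boundary and entropy}, Ann. Probab. 11 (1983).
\bibitem{KPS} A. Karrass, A. Pietrowski and D. Solitar, \emph{Finite and infinite cyclic extensions of free groups}, J. Austral. Math. Soc. 16 (1973).
\bibitem{Ma} J. Ma, \emph{Urysohn 1-width for 4 and 5 manifolds with positive biRicci curvature}, arXiv:2402.18141.
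\bibitem{Man} J. Manning, \emph{Geometry of pseudocharacters}, Geom. Topol. 9 (2005).
\bibitem{MWY} L. Mazurowski, T. Wang and X. Yao, \emph{On the topology of manifolds with positive intermediate curvature}, arXiv:2503.13815.
\bibitem{OA1} OpenAI, \emph{Positive scalar curvature and uniform codimension-two width}, preprint, September 2026, github.com/openai/math.
\bibitem{OA2} OpenAI, \emph{Spectral scalar curvature and uniform Urysohn width}, preprint, October 2026, github.com/openai/math.
\bibitem{SchY} R. Schoen and S.-T. Yau, \emph{Proof of the positive mass theorem II}, Comm. Math. Phys. 79 (1981).
\bibitem{SY1} Y. Shen and R. Ye, \emph{On stable minimal surfaces in manifolds of positive bi-Ricci curvatures}, Duke Math. J. 85 (1996).
\bibitem{SY2} Y. Shen and R. Ye, \emph{On the geometry and topology of manifolds of positive bi-Ricci curvature}, arXiv:dg-ga/9708014.
\bibitem{Simon} L. Simon, \emph{Lectures on Geometric Measure Theory}, Australian National University, 1983.
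\bibitem{Tanno} S. Tanno, \emph{$L^2$ harmonic forms and stability of minimal hypersurfaces}, J. Math. Soc. Japan 48 (1996).
\bibitem{Var} N. Varopoulos, \emph{Long range estimates for Markov chains}, Bull. Sci. Math. 109 (1985).
\bibitem{WXYZ} J. Wang, Z. Xie, G. Yu and B. Zhu, \emph{Filling radius, quantitative $K$-theory and positive scalar curvature}, arXiv:2311.15347.
\bibitem{Xu} K. Xu, \emph{Dimension constraints in some problems involving intermediate curvature}, arXiv:2301.02730.
\bibitem{Zhu1} J. Zhu, \emph{Width estimate and doubly warped product}, Trans. Amer. Math. Soc. 374 (2021).
\bibitem{Zhu2} J. Zhu, \emph{Sharp volume and systolic inequalities under positive bi-Ricci curvature}, arXiv:2611.35643.
\end{thebibliography}

\end{document}
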